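\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\Bi}{\mathrm{Bi}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{On the Poisson statistics of the zeros of Bessel functions of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The first $K$ zeros of the Bessel functions $J_m(x)$, $m=0,1,2,\ldots$, are merged into one sequence. Up to height $X$, this sequence is shown to have Poisson correlations of every order and asymptotically independent, exponentially distributed spacings, whenever $K\to\infty$ and $K=X^{o(1)}$. This proves the Berry--Tabor conjecture for the whispering gallery modes of the disc in that range. No parameter is averaged over, and the same holds for every circular sector, with Dirichlet or Neumann conditions. The exponential law is also obtained for the whole of the lower spectrum of the ball, in almost all large dimensions. The main step is a lower bound for integer linear forms in the zeros of the Airy function.
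\end{abstract}

\section{Introduction}

Let $j_{\nu,k}$ denote the $k$th positive zero of $J_\nu(x)$. The numbers $j_{m,k}^2$ are the energy levels of a quantum particle in the unit disc, and this is one of the main reasons for asking how Bessel functions depend on their order. Dunster [6] obtained integral representations and uniform Airy approximations for $\partial J_\nu/\partial\nu$. At $j=j_{\nu,k}$ his first representation reduces to a form of Schl\"afli's formula,
\begin{equation}
\frac{dj}{d\nu}=\frac12\pi^2\nu\,j\,Y_\nu^2(j)\int_0^j\frac{J_\nu^2(t)}{t}\,dt. \label{schlafli}
\end{equation}
Thus the motion of each zero is well understood. Our concern is how the zeros belonging to different orders lie relative to one another.

Berry and Tabor [2] conjectured that the levels of a typical integrable system, with degeneracies due to symmetry removed, are locally distributed like a Poisson process. In particular their spacings should have an exponential distribution. The Poisson law was proved by Sinai [19] and Major [14] for models built from a random non-smooth curve. For flat tori and boxes there are results on the pair correlation ([7], [11], [15], [18]), and on finitely many higher correlations for almost all tori of large dimension [20]. Among explicit sequences modulo one, the first shown to have Poisson correlations of all orders was $\alpha(\log n)^A$, $A>1$, by Lutsko and Technau [13]. We know of no corresponding result for a natural family of modes of a fixed plane billiard.

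Here we prove such a result for the whispering gallery modes of the disc, that is, for the zeros
\[
j_{m,k}\le X,\qquad m=0,1,2,\ldots,\qquad 1\le k\le K.
\]
If $K\to\infty$ in any manner with $\log K/\log X\to0$, then their spacings, multiplied by $K$, have the limiting density $e^{-s}$. In fact the Poisson law already holds among the roughly $K$ zeros in almost every single unit interval. Each fixed correlation function is Poisson in a range $K\le X^\delta$, with error $O(K^{-1/2+\varepsilon})$. These modes have density zero in the spectrum, and we do not prove the conjecture for the full spectrum of the disc, in which $K$ is comparable to $X$.

The difficulty is arithmetic. For fixed $k$ the zeros form a slowly drifting progression, and the rate of drift is proportional to the $k$th zero of the Airy function. Independence of the progressions would follow from the linear independence of the Airy zeros over $\mathbb{Q}$, which is unknown. We show that a quantitative substitute holds once very few zeros are discarded. The use of o-minimality and functional transcendence to count relations among Bessel zeros is due to Binyamini, Kiro, Kozma and Pila [3], who count exact solutions of a given system of algebraic equations. We need approximate solutions of polynomially many equations at once, and for this we use Habegger's extension [9] of the Pila--Wilkie theorem [17]. We also mention that Hughes and Rudnick [10] used lower bounds for linear forms in square roots to obtain a Gaussian law for lattice points, in a similar subpolynomial range.

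We first approximate the zeros locally by a periodic set (\S2), and then prove the bound for linear forms (\S3). The correlation functions are found in \S4, and the spacing distribution, with the application to balls, in \S5.

\section{Uniform approximations for zeros of large order}

Fix $\alpha>0$ and $\beta\ge0$, and put $\nu_m=\alpha m+\beta$ for $m=0,1,2,\ldots$. Two cases are treated together.
\begin{itemize}
\item In the \emph{Dirichlet case}, $z_k(\nu)=j_{\nu,k}$, and $a_k$ is the $k$th positive zero of $\Ai(-x)$.
\item In the \emph{Neumann case}, $z_k(\nu)=j'_{\nu,k}$ is the $k$th zero of $J_\nu'$, and $a_k$ is the $k$th positive zero of $\Ai'(-x)$.
\end{itemize}
The disc corresponds to $\alpha=1$, $\beta=0$. A sector of angle $\pi/\alpha$ corresponds to $\beta=\alpha$ in the Dirichlet case and $\beta=0$ in the Neumann case. All constants may depend on $\alpha$ and $\beta$.

In both cases $a_k>1$ and $a_k\sim(3\pi k/2)^{2/3}$. Also $z_k(\nu)\ge\nu$, and $z_k(\nu)$ increases with $\nu$ [21, \S\S15.3, 15.6]. Olver's uniform approximations [16, \S10.21(viii)], expanded about the turning point, give
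\begin{equation}
z_k(\nu)=\nu+a_k\left(\tfrac12\nu\right)^{1/3}+O\left(k^{4/3}\nu^{-1/3}\right)\qquad(1\le k\le\nu). \label{olver}
\end{equation}
We write
\[
y_{m,k}=\frac{z_k(\nu_m)-\beta}{\alpha},\qquad t_n=\frac1\alpha\left(\tfrac12\nu_n\right)^{1/3},\qquad \theta_k(n)=t_na_k\bmod1,
\]
and denote by $\mathcal{Y}_K$ the family of all $y_{m,k}$ with $m\ge0$ and $1\le k\le K$. Each label $(m,k)$ is counted once. We call $[n,n+1)$ the $n$th \emph{cell}, and $\theta_k(n)$ the $k$th \emph{phase}.

\begin{lemma}\label{local}
Let $n$ be large, $k\le n^{1/10}$ and $m\in\Z$. Suppose either that $|m+t_na_k-n|\le5$, or that $m\ge0$ and $|y_{m,k}-n|\le5$. Then $m\ge n/2$ and
\begin{equation}
y_{m,k}=m+t_na_k+O\left(n^{-1/5}\right). \label{periodic}
\end{equation}
\end{lemma}

\begin{proof}
Under the first hypothesis $m=n+O(k^{2/3}n^{1/3})$. Under the second, $m\le y_{m,k}\le n+5$. Moreover $y_{\lfloor n/2\rfloor,k}<n-5$ by (\ref{olver}), so monotonicity in the order gives $m\ge n/2$. Then (\ref{olver}) again shows that $m=n+O(k^{2/3}n^{1/3})$. In either case
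\[
(t_m-t_n)a_k=O\left(k^{4/3}n^{-1/3}\right)=O\left(n^{-1/5}\right),
\]
and (\ref{periodic}) follows from (\ref{olver}).
\end{proof}

Thus near $n$ the successive points with a given $k$ are $1+o(1)$ apart. In particular the $n$th cell contains at most $2K$ points of $\mathcal{Y}_K$ when $K\le n^{1/10}$.

\section{Linear forms in the zeros of Airy functions}

We begin by interpolating the sequence $a_k$. In the two cases respectively, define a continuous function $\kappa(x)$ for $x>0$ by
\begin{equation}
\tan\pi\kappa(x)=\frac{\Ai(-x)}{\Bi(-x)},\qquad \tan\pi\kappa(x)=\frac{\Ai'(-x)}{\Bi'(-x)}, \label{phase}
\end{equation}
with $\kappa(a_1)=1$. The Wronskian $\Ai\,\Bi'-\Ai'\,\Bi=1/\pi$ gives, respectively,
\begin{equation}
\pi^2\kappa'(x)=\frac1{\Ai^2(-x)+\Bi^2(-x)},\qquad \pi^2\kappa'(x)=\frac{x}{\Ai'^2(-x)+\Bi'^2(-x)}. \label{dphase}
\end{equation}
Hence $\kappa$ has an inverse $a(\cdot)$, analytic on a neighborhood of $[1,\infty)$, with $a(k)=a_k$.

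The structure $\R_{\mathcal G}$ of van den Dries and Speissegger [5] is o-minimal and polynomially bounded. It defines all restricted analytic functions. It also defines, near $0^+$, every real function $w$ that extends holomorphically to a sector about the positive axis of opening greater than $\pi$, provided that all its derivatives have limits at $0$ and $|w^{(l)}|\le C^{l+1}l!^2$ there. The next lemma is essentially [3, Lemma 2.1].

\begin{lemma}\label{definable}
The function $a$ on $[1,\infty)$ is definable in $\R_{\mathcal G}$.
\end{lemma}

\begin{proof}
Put $\xi=\frac23x^{3/2}$, and let $\mu=\frac13$ or $\frac23$ in the two cases. Express the Airy functions in terms of $H^{(1)}_\mu(\xi)$ [16, \S9.6], and use Hankel's integral [21, \S6.12]. This gives $\pi\kappa(x)=\xi+\arg W(1/\xi)+\text{constant}$, where
\[
W(\tau)=\int_0^\infty e^{-u}u^{\mu-1/2}\left(1+\tfrac12\ii u\tau\right)^{\mu-1/2}du.
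\]
Rotating the path to $\arg u=-3\pi/8$ continues $W$ to the sector $|\arg\tau|<3\pi/4$, $0<|\tau|<2$. There $|1+\frac12\ii u\tau|\ge\sin(\pi/8)$. Differentiation under the integral shows that $|W^{(l)}|\le C^{l+1}l!^2$ and that the derivatives have limits at $0$. So $\operatorname{Re}W$ and $\operatorname{Im}W$ are definable on $[0,\frac32]$. On this interval $|\arg W|\le\pi/12$, so $\arg W$ is given by a restricted arctangent. Therefore $\kappa$ is definable on $[1,\infty)$, and so is $a$.
\end{proof}

The following proposition can be deduced from [3, Theorem 1.4]. We give a direct proof, using ideas of Ax [1] and Kolchin [12]; see also [4].

\begin{proposition}\label{ax}
Let $\kappa_1(s),\ldots,\kappa_p(s)$ be distinct nonconstant real-analytic functions on an open interval, with values in $[1,\infty)$, and algebraic over $\C(s)$. Then $a(\kappa_1),\ldots,a(\kappa_p)$ are algebraically independent over $\C(s)$.
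\end{proposition}

\begin{proof}
Put $x_i=-a(\kappa_i)$, $e_i=\exp(\pi\ii\kappa_i)$, and
\[
\Phi(x)=\sqrt\pi\begin{pmatrix}\Ai(x)&\Bi(x)\\ \Ai'(x)&\Bi'(x)\end{pmatrix},\qquad P(x)=\begin{pmatrix}0&1\\x&0\end{pmatrix},
\]
so that $\det\Phi=1$ and $\Phi'=P\Phi$. Let $\mathcal L$ be the field generated over $\C(s)$ by the $\kappa_i$ and $e_i$. Let $\mathcal M$ be generated over $\mathcal L$ by the $x_i$ and the entries of $\Phi_i=\Phi(x_i)$. By (\ref{dphase}), $\mathcal M$ is closed under $\partial=d/ds$, and its field of constants is $\C$.

By (\ref{phase}) and the Wronskian, each $\Phi_i$ contributes at most two to the transcendence degree of $\mathcal M$ over $\mathcal L(x_1,\ldots,x_p)$. It therefore suffices to prove
\begin{equation}
\operatorname{trdeg}(\mathcal M/\mathcal L)\ge3p. \label{trdeg}
\end{equation}

Let $d$ be the K\"ahler differential of $\mathcal M/\C$, and set
\[
\omega_i=\Phi_i^{-1}\left\{d\Phi_i-P(x_i)\Phi_i\,dx_i\right\},\qquad \chi_i=e_i^{-1}de_i-\pi\ii\,d\kappa_i.
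\]
Together these forms define an $\mathcal M$-linear map $\omega$ from the $\C$-derivations of $\mathcal M$ to $\mathcal M\otimes\mathfrak g$, where $\mathfrak g=\mathfrak{sl}_2(\C)^p\oplus\C^p$. We have $\omega(\partial)=0$, $d\omega_i+\omega_i\wedge\omega_i=0$ and $d\chi_i=0$. The last two identities say that
\begin{equation}
\omega([D,D'])=D\omega(D')-D'\omega(D)+[\omega(D),\omega(D')]. \label{MC}
\end{equation}
Taking $D=\partial$ shows that the image of $\omega$ is stable under $\partial$. Its reduced echelon basis therefore has constant entries, so the image is $\mathcal M\otimes\mathfrak h$ for a subspace $\mathfrak h\subset\mathfrak g$. By (\ref{MC}), $\mathfrak h$ is a Lie subalgebra.

Suppose that $\mathfrak h$ projects onto $\mathfrak{sl}_2^p$. Then $\mathfrak h$ contains $[\mathfrak h,\mathfrak h]=\mathfrak{sl}_2^p\oplus0$. Hence there are $3p$ derivations $D$ with independent images under $\omega$ and with all $\chi_i(D)=0$. Replacing $D$ by $D-(Ds)\partial$, we may assume $Ds=0$. Then $D\kappa_i=0$ and $De_i=0$. These derivations thus vanish on $\mathcal L$, which proves (\ref{trdeg}).

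It remains to rule out a proper projection. In that event Goursat's lemma leaves two possibilities. Either the projection to some factor $\mathfrak{sl}_2$ is proper, and hence conjugate to an upper triangular subalgebra, or the projection to some pair of factors is the graph of an inner automorphism. Note that replacing $\Phi_i$ by $\Phi_iC$, with $C\in SL_2(\C)$, replaces $\omega_i$ by $C^{-1}\omega_iC$.

In the first case the lower left entry of some $C^{-1}\omega_iC$ vanishes. If $(y,y')^T$ is the first column of $\Phi C$ and $w=y'(x_i)/y(x_i)$, this means
\[
dw=(x_i-w^2)\,dx_i.
\]
So $w$ is algebraic over $\C(x_i)$, and the meromorphic function $y'/y$ is rational. But the equation $w'+w^2=x$ has no rational solution, as one sees by comparing degrees at infinity.

In the second case $\omega_j=C^{-1}\omega_iC$ for some $i\ne j$. The matrix $U=\Phi_jC^{-1}\Phi_i^{-1}$ then satisfies
\[
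dU=P(x_j)U\,dx_j-UP(x_i)\,dx_i,
\]
so its entries are algebraic over $\C(x_i,x_j)$. If $x_i$ and $x_j$ were algebraically independent, we would have $\partial U/\partial x_j=P(x_j)U$. This would give a nonzero algebraic solution of $y''=xy$, which again is excluded by comparing degrees at infinity. Hence $x_i$, $x_j$ and the entries of $U$ are meromorphic functions on a compact Riemann surface $\Sigma$. Since $\Phi$ is entire, the identity $\Phi(x_j)=U\Phi(x_i)C$ holds throughout $\Sigma$ away from their poles.

Let $Y=(\Ai,\Ai')^T$, and let $\widetilde Y=(y,y')^T$ be the first column of $\Phi C$. As $\det U=1$, in a local parameter $\tau$ at any point of $\Sigma$ we have
\begin{equation}
\log\|Y(x_j)\|=\log\|\widetilde Y(x_i)\|+O\left(\log|1/\tau|\right). \label{growth}
\end{equation}
Every nonzero solution of Airy's equation grows exponentially in some sector, so $x_i$ and $x_j$ have the same poles.

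At such a pole choose a small $\tau$-sector in which $|\arg x_j|<\pi/6$ and $\arg x_i$ stays away from $\pm\pi/3$ and $\pi$. By (\ref{growth}), $\widetilde Y(x_i)$ is exponentially small there. Hence $y(x)$ is a multiple of $\Ai(\rho x)$, where $\rho^3=1$ and $|\arg(\rho x_i)|<\pi/3$ in the sector. The root $\rho$ is determined by $y$, and so is the same at every pole. Now (\ref{growth}) gives
\[
\operatorname{Re}\left\{x_j^{3/2}-(\rho x_i)^{3/2}\right\}=O\left(\log|1/\tau|\right)
\]
in an open sector, with principal branches. The Puiseux series in braces therefore has no negative powers, and $x_j-\rho x_i=O(|x_j|^{-1/2})$. Thus $x_j-\rho x_i$ has no poles on $\Sigma$ and vanishes at the poles of $x_j$, so it is identically zero. Both $x_i$ and $x_j$ are negative on the original interval. Hence $\rho=1$ and $\kappa_i=\kappa_j$, contrary to hypothesis.
\end{proof}

We shall use the following case of Habegger's theorem [9, Theorem 6, with $e=1$ and $\lambda=\theta^{-1}$]. Distances are in the maximum norm.

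\begin{lemma}[Habegger]\label{habegger}
Let $V\subset\R^l$ be closed and definable in a polynomially bounded o-minimal structure, and let $\varepsilon>0$. There exist $c,\lambda\ge1$ such that for each $T\ge1$ there are at most $cT^\varepsilon$ sets $\Omega\subset V$ with the following properties. Each is a connected open subset of the nonsingular locus of a real algebraic set. If $v\in V$ is at distance less than $c^{-1}T^{-\lambda}$ from a rational point of height at most $T$, then $v$ is at distance less than $1/T$ from one of them.
\end{lemma}

\begin{theorem}\label{forms}
Let $q$ and $B$ be positive integers, and let $\eta>0$. There exist $C$ and $A_0$ such that, for every $K\ge2$, there is a set $E\subset\{1,\ldots,K\}$ with $|E|\le CK^\eta$ for which
\begin{equation}
\left|h_1a_{k_1}+\cdots+h_pa_{k_p}\right|\ge K^{-A_0} \label{lower}
\end{equation}
whenever $1\le p\le q$, the $k_i$ are distinct members of $\{1,\ldots,K\}\setminus E$, and the $h_i$ are integers with $0<|h_i|\le K^B$.
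\end{theorem}

\begin{proof}
It suffices to treat one value of $p$. Let $V$ be the set of $(\boldsymbol\kappa,\mathbf h)\in[1,\infty)^p\times\R^p$ such that
\begin{equation}
\sum_{i=1}^ph_ia(\kappa_i)=0,\qquad |h_i|\ge\tfrac12,\qquad |\kappa_i-\kappa_j|\ge\tfrac12\quad(i\ne j). \label{V}
\end{equation}
This set is closed, and it is definable in $\R_{\mathcal G}$ by Lemma \ref{definable}. Apply Lemma \ref{habegger} with $\varepsilon=\eta/B$ and $T=4K^B$.

We claim that $\boldsymbol\kappa$ is constant on each of the resulting sets $\Omega$. If not, the implicit function theorem provides an analytic arc $(\boldsymbol\kappa(s),\mathbf h(s))$ in $\Omega$, with coordinates algebraic over $\C(s)$, on which $\boldsymbol\kappa$ is nonconstant. By (\ref{V}) the nonconstant $\kappa_i(s)$ are distinct, and no $h_i(s)$ vanishes. The equation in (\ref{V}) is then a nontrivial algebraic relation among the corresponding $a(\kappa_i(s))$. This contradicts Proposition \ref{ax}.

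Choose $A_0$ so that $K^{-A_0}\le c^{-1}T^{-\lambda}$ for all $K\ge2$. Suppose that $(\mathbf k,\mathbf h)$ violates (\ref{lower}), with distinct $k_i\le K$ and $0<|h_i|\le K^B$. Since $a_{k_1}>1$, changing $h_1$ by less than $c^{-1}T^{-\lambda}\le\frac14$ produces a point of $V$. Hence $\mathbf k$ is within $\frac14$ of the constant value of $\boldsymbol\kappa$ on some $\Omega$. There are thus at most $cT^{\eta/B}$ such integer vectors $\mathbf k$, and we take $E$ to be the set of all their entries.
\end{proof}

\section{Correlation functions of the zeros}

In this section $\gamma>0$ is fixed, $N$ and $H$ are integers with
\[
N^{2/3+\gamma}\le H\le N,
\]
and $\mathbb E$ and $\mathbb P$ refer to an integer $n$ chosen uniformly from $(N,N+H]$. We first show that any bounded number of the phases, outside a small set of indices, are almost exactly independent.

\begin{proposition}\label{independence}
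Let $q$ and $A_1$ be positive integers, and let $\eta>0$. There exists $\delta>0$ such that, if $2\le K\le N^\delta$, there is a set $E\subset\{1,\ldots,K\}$ with $|E|=O(K^\eta)$ for which
\begin{equation}
\mathbb E\,G\left(\theta_{k_1}(n),\ldots,\theta_{k_p}(n)\right)=\int_{(\R/\Z)^p}G+O\left(K^{-A_1}\|G\|\right) \label{indep}
\end{equation}
whenever $p\le q$ and the $k_i$ are distinct members of $\{1,\ldots,K\}\setminus E$. Here $\|G\|$ is the sum of the supremum norm and the Lipschitz constant of $G$.
\end{proposition}

\begin{proof}
Take $E$ and $A_0$ from Theorem \ref{forms} with $B=2A_1$, and assume $\|G\|=1$. Convolution with the Fej\'er kernel of degree $K^B$ in each variable changes $G$ uniformly by $O(K^{-B}\log K)=O(K^{-A_1})$. The result has the same mean as $G$, and has $O(K^{Bq})$ Fourier coefficients, each of modulus at most one.

For a nonzero frequency $\mathbf h$ put $\Lambda=\sum h_ia_{k_i}$. Then $K^{-A_0}\le|\Lambda|=O(K^{B+1})$. On $[N,2N]$ the derivative of $\Lambda t_n$ with respect to $n$ is monotonic and of exact order $|\Lambda|N^{-2/3}$. Its modulus is less than $\frac12$ if $\delta$ is small enough. The Kusmin--Landau inequality [8, Theorem 2.1] therefore gives
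\[
\mathbb E\exp(2\pi\ii\Lambda t_n)=O\left(\frac{N^{2/3}}{H|\Lambda|}\right)=O\left(K^{A_0}N^{-\gamma}\right).
\]
The nonzero frequencies contribute $O(K^{Bq+A_0}N^{-\gamma})$ in all, and this is $O(K^{-A_1})$ for small $\delta$.
\end{proof}

For $r\ge2$ and a function $f$ on $\R^{r-1}$, the $r$-point correlation in the $n$th cell is
\[
R_f(n,K)=\frac1K\sum f\left(K(y_2-y_1),\ldots,K(y_r-y_1)\right).
\]
The sum is over $r$-tuples from $\mathcal Y_K$ with distinct labels and with $n\le y_1<n+1$. For $r=1$ we take $f=1$ and $\int f=1$, so that $KR_f$ is the number of points in the cell.

\begin{theorem}\label{correlations}
Let $r\ge1$, let $f$ be a real Lipschitz function of compact support on $\R^{r-1}$, and let $\varepsilon,A>0$. There exists $\delta>0$ such that, if $K\le N^\delta$, then
\begin{equation}
R_f(n,K)=\int f+O\left(K^{-1/2+\varepsilon}\right) \label{poisson}
\end{equation}
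for all but $O(HK^{-A})$ integers $n\in(N,N+H]$. The implied constants are independent of $K$, $N$ and $H$.
\end{theorem}

\begin{proof}
We may assume that $K$ is large, since otherwise every $n$ may be counted as exceptional. Put $\eta=1/(2r)$, and choose integers $u\ge(A+1)/\eta$ and $b\ge A/(2\varepsilon)$. Apply Proposition \ref{independence} with $q=\max\{u,2br\}$ and $A_1=q+1$, and arrange also that $\delta\le1/(5r+5)$.

Let $f$ be supported in $[-S,S]^{r-1}$, where $S\ge1$. Define
\[
F(\vartheta_1,\ldots,\vartheta_r)=\sum_{l_2,\ldots,l_r\in\Z}f\left(K(\vartheta_2-\vartheta_1+l_2),\ldots,K(\vartheta_r-\vartheta_1+l_r)\right)
\]
on $(\R/\Z)^r$. This function is bounded, has Lipschitz constant $O(K)$, and has mean $K^{1-r}\int f$. Put
\[
R^*(n)=\frac1K\sum_{\mathbf k}F\left(\theta_{k_1}(n),\ldots,\theta_{k_r}(n)\right),
\]
where $\mathbf k$ runs over $r$-tuples of distinct members of $\{1,\ldots,K\}\setminus E$.

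We first bound the largest number $Q(n)$ of phases $\theta_k(n)$, $k\le K$, in an arc of length $4S/K$. Each such arc lies in one of $K$ fixed arcs of length $(4S+1)/K$. Apply (\ref{indep}) to a product of Lipschitz majorants of the indicator of a fixed arc. This shows that $u$ given phases with indices outside $E$ all lie in it with probability $O(K^{-u})$. So the expected number of $u$-element sets of such indices whose phases lie in a common fixed arc is $O(K)$. If $Q(n)>|E|+K^\eta$, the number of these sets is at least a constant times $K^{u\eta}$. Markov's inequality gives
\begin{equation}
\mathbb P\left\{Q(n)>|E|+K^\eta\right\}=O\left(K^{1-u\eta}\right)=O\left(K^{-A}\right). \label{clusters}
\end{equation}

Next we compare $R_f$ with $R^*$. By Lemma \ref{local}, a tuple contributing to $R_f$ has distinct indices $k_i$. Each index has exactly one point in the $n$th cell, unless its phase is within $O(N^{-1/5})$ of zero. There are at most $Q(n)$ indices of the latter kind. Any given index occurs in $O(Q(n)^{r-1})$ nonzero terms of either sum. Discard the terms that involve one of these indices or an index in $E$, and use (\ref{periodic}) in the others. We obtain
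\[
R_f(n,K)-R^*(n)=O\left(\frac{(|E|+Q(n))\,Q(n)^{r-1}}{K}+K^rN^{-1/5}\right).
\]
Outside the event in (\ref{clusters}) this is $O(K^{-1/2})$.

Finally we estimate a high moment of $R^*$. Write
\[
R^*-\mu=\frac1K\sum_{\mathbf k}G_{\mathbf k},\qquad G_{\mathbf k}=F(\theta_{k_1},\ldots,\theta_{k_r})-K^{1-r}\int f,
\]
where the constant $\mu$ equals $\int f+O(K^{\eta-1})$. Then $K^{2b}(R^*-\mu)^{2b}$ is a sum of at most $K^{2br}$ products. Each involves at most $q$ phases and has norm $O(K)$. By (\ref{indep}), replacing the phases by independent uniform variables changes $\mathbb E(R^*-\mu)^{2b}$ by $O(K^{-2b})$.

For independent variables, join two factors of a product when they share an index. The expectation splits over the connected components. It vanishes if some component consists of a single factor, so we need only consider products with at most $b$ components. Now
\[
|G_{\mathbf k}|\le C\,\mathbf 1\{\text{its $r$ phases are within $2S/K$ of each other}\}+CK^{1-r}.
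\]
Hence the integral of $|G_{\mathbf k}|$ over any $w\le r-1$ of its variables is $O(K^{-w})$, uniformly in the others. Order the factors in a component so that each after the first shares an index with an earlier one, and integrate out the new variables in reverse order. A component with $v$ distinct indices then has expectation $O(K^{1-v})$. There are at most $K^v$ choices of those indices, so each component contributes $O(K)$. The number of patterns of coincidences among the indices is bounded. Therefore
\[
\mathbb E(R^*-\mu)^{2b}=O\left(K^{-b}\right).
\]
It follows that $|R^*-\mu|>K^{-1/2+\varepsilon}$ with probability $O(K^{-2b\varepsilon})=O(K^{-A})$, and (\ref{poisson}) is proved.
\end{proof}

\noindent\textbf{Remark.} Since $R_f=O(K^{r-1})$ for every $n$, the choice $A=r$ shows that (\ref{poisson}) also holds for $\mathbb E\,R_f(n,K)$, with no cells removed. For individual cells an exceptional set is unavoidable. Indeed, for fixed $K$, Dirichlet's theorem gives arbitrarily large $t$ for which all of $ta_1,\ldots,ta_K$ are as close to integers as we please. Since $t_{n+1}-t_n\to0$, all $K$ phases cluster together for infinitely many $n$.

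\section{The distribution of spacings}

List $\mathcal Y_K$ as $y_{(1)}\le y_{(2)}\le\cdots$, and let $g_i=K(y_{(i+1)}-y_{(i)})$. For $l\ge1$ and $\mathbf s\in[0,\infty)^l$, let $\mathcal N(n,K;\mathbf s)$ be the number of $i$ such that
\[
n\le y_{(i)}<n+1,\qquad g_i\le s_1,\quad\ldots,\quad g_{i+l-1}\le s_l.
\]
The deviation from the Poisson law in the $n$th cell is
\[
\Delta_l(n,K)=\sup_{\mathbf s}\left|\frac{\mathcal N(n,K;\mathbf s)}K-\prod_{j=1}^l\left(1-e^{-s_j}\right)\right|.
\]
We can now state the main result.

\begin{theorem}\label{main}
Let $\alpha>0$, $\beta\ge0$ and $l\ge1$. In both the Dirichlet and Neumann cases the following hold.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$ there exist $K_0$, $\delta>0$ and a set $\mathcal B$ of positive integers, of upper density at most $\varepsilon$, such that
\[
\Delta_l(n,K)\le\varepsilon\qquad\left(n\notin\mathcal B,\quad K_0\le K\le n^\delta\right).
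\]
\item[(ii)] If $K(n)\to\infty$ and $K(n)=n^{o(1)}$, then $\Delta_l(n,K(n))\to0$ as $n\to\infty$ through a set of density one.
\item[(iii)] If $K=K(X)\to\infty$ and $K=X^{o(1)}$, then, uniformly in $\mathbf s$,
\[
\lim_{X\to\infty}\frac{\#\left\{i:y_{(i)}\le X,\ g_i\le s_1,\ldots,g_{i+l-1}\le s_l\right\}}{\#\left\{i:y_{(i)}\le X\right\}}=\prod_{j=1}^l\left(1-e^{-s_j}\right).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a countable family $\mathcal F$ of compactly supported Lipschitz functions as follows. It contains the constant $1$ for $r=1$. For every $r\ge2$ and every rational box in $\R^{r-1}$, it contains majorants and minorants of the indicator whose integrals are arbitrarily close to the volume.

Consider any sequence of pairs $(n,K)$ along which $R_f(n,K)\to\int f$ for all $f\in\mathcal F$. The same convergence then holds for indicators of boxes. Pick a point $y$ of $\mathcal Y_K$ uniformly from the $n$th cell, and form the process of points $K(y'-y)$, where $y'$ runs over the other points of $\mathcal Y_K$. The joint factorial moments of its counts in disjoint bounded intervals are, up to a factor tending to one, correlations of indicators of boxes. They therefore tend to the corresponding products of lengths. By the method of moments the process converges to a Poisson process of unit intensity. In particular the probability of a tie at $y$ tends to zero, and the next $l$ spacings converge in law to independent exponential variables. The limiting distribution function is continuous, so $\Delta_l(n,K)\to0$ along the sequence.

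Consequently, given $\varepsilon$, there are a finite set $\mathcal F_0\subset\mathcal F$ and a number $\sigma>0$ such that
\begin{equation}
\left|R_f(n,K)-\int f\right|\le\sigma\quad(f\in\mathcal F_0) \label{finite}
\end{equation}
implies $\Delta_l(n,K)\le\varepsilon$. For otherwise a diagonal sequence would contradict the preceding paragraph.

Apply Theorem \ref{correlations} to each $f\in\mathcal F_0$, with $H=N$, $A=2$ and error $O(K^{-1/4})$. If $K_0$ is large and $\delta\le\frac1{10}$ is small, the number of $n\in(N,2N]$ for which (\ref{finite}) fails for some $K\in[K_0,n^\delta]$ is
\[
O\Bigl(N\sum_{K\ge K_0}K^{-2}\Bigr)=O(N/K_0).
\]
Summing over dyadic intervals and increasing $K_0$ proves (i).

By (i), the set of $n$ with $\Delta_l(n,K(n))>\varepsilon$ has density zero for each $\varepsilon>0$. A diagonal argument gives (ii).

For (iii), the inequality $y_{m,k}\ge m$ shows that there are only $O(K\sqrt X)$ points in cells with $n<\sqrt X$. For the other cells $K_0\le K\le n^\delta$ when $X$ is large. Those with $n\in\mathcal B$, together with the last cell, contain $O(\varepsilon KX)$ points by Lemma \ref{local}. Sum (i) over the remaining cells, noting that the limit $s_j\to\infty$ also controls the denominator. The result follows on letting $\varepsilon\to0$.
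\end{proof}

In high dimensions the lowest modes of a ball are all of whispering gallery type, so no restriction on $k$ has to be imposed. The Dirichlet eigenfrequencies of the unit ball in $\R^d$ are $j_{\nu^*+\ell,k}$, where $\nu^*=\frac12d-1$, $\ell\ge0$ and $k\ge1$. Those with $\ell=0$ belong to the radial eigenfunctions. Remove the rotational degeneracy by counting each pair $(\ell,k)$ once, and list all the frequencies as $w_1\le w_2\le\cdots$. Their local density at $w$ is
\[
\varrho_d(w)=\#\{k:j_{\nu^*,k}\le w\}.
\]

\begin{corollary}
Let $L=L(d)$ be integers with $L\to\infty$ and $L=d^{o(1)}$. As $d\to\infty$ through a set of density one,
\[
\frac{\#\left\{i:w_i<j_{\nu^*,L},\ \varrho_d(w_i)(w_{i+1}-w_i)\le s\right\}}{\#\left\{i:w_i<j_{\nu^*,L}\right\}}\longrightarrow1-e^{-s},
\]
uniformly for $s\ge0$.
\end{corollary}

\begin{proof}
Take $\alpha=1$, and $\beta=0$ or $\frac12$ according as $d$ is even or odd. By monotonicity in the order, the frequencies in $[j_{\nu^*,K},j_{\nu^*,K+1})$ are exactly the points of $\beta+\mathcal Y_K$ in that interval, and $\varrho_d=K$ there. By (\ref{olver}), the interval $[\nu^*,j_{\nu^*,L})$ has length of exact order $d^{1/3}L^{2/3}$, and the number of frequencies in it has exact order $d^{1/3}L^{5/3}$. Divide it into cells, translated by $\beta$. Each contains at most $2L$ of these frequencies.

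Given $\varepsilon$, take $K_0$ and $\mathcal B$ from Theorem \ref{main}(i) with $l=1$. The cells below $j_{\nu^*,K_0}$, and those within distance two of some $j_{\nu^*,K}$ with $K\le L$, number $O(K_0^{2/3}d^{1/3}+L)$. They therefore contain a vanishing proportion of the frequencies.

By the Hardy--Littlewood maximal inequality on $\Z$, the set of $d$ for which more than a proportion $\sqrt\varepsilon$ of the cells have index in $\mathcal B$ has upper density $O(\sqrt\varepsilon)$. For all other $d$, sum Theorem \ref{main}(i) over the remaining cells, with $K$ equal to the local value of $\varrho_d$. This gives the stated limit with error $O(\sqrt\varepsilon)+o(1)$. Since $\varepsilon$ is arbitrary, a diagonal argument completes the proof.
\end{proof}

\noindent\textbf{Remark.} The condition $K\to\infty$ in Theorem \ref{main} is necessary, because for fixed $K$ the spacings $g_i$ are at most $K+o(1)$. The restriction $K=X^{o(1)}$ comes from the method. The exponent $\delta$ in Theorem \ref{correlations} depends on $r$, and Lemma \ref{habegger} gives no explicit value for it.

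\begin{thebibliography}{99}

\bibitem{1} J. Ax, On Schanuel's conjectures. Ann. of Math. (2) 93 (1971), 252--268.

\bibitem{2} M. V. Berry and M. Tabor, Level clustering in the regular spectrum. Proc. Roy. Soc. London Ser. A 356 (1977), 375--394.

\bibitem{3} G. Binyamini, A. Kiro, G. Kozma and J. Pila, Counting Bessel zeros and applications. (2026), arXiv:2610.28477.

\bibitem{4} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, A differential approach to Ax--Schanuel, I. (2021), arXiv:2102.03384.

\bibitem{5} L. van den Dries and P. Speissegger, The field of reals with multisummable series and the exponential function. Proc. London Math. Soc. (3) 81 (2000), 513--565.

\bibitem{6} T. M. Dunster, On the order derivatives of Bessel functions. Constr. Approx. 46 (2017), 47--68.

\bibitem{7} A. Eskin, G. Margulis and S. Mozes, Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori. Ann. of Math. (2) 161 (2005), 679--725.

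\bibitem{8} S. W. Graham and G. Kolesnik, \textit{Van der Corput's Method of Exponential Sums}. Cambridge Univ. Press, Cambridge, 1991.

\bibitem{9} P. Habegger, Diophantine approximations on definable sets. Selecta Math. (N.S.) 24 (2018), 1633--1675. Numbering as in arXiv:1608.04547.

\bibitem{10} C. P. Hughes and Z. Rudnick, On the distribution of lattice points in thin annuli. Int. Math. Res. Not. 2004, no. 13, 637--658.

\bibitem{11} W. Kim, J. Marklof and M. Welsh, Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for 3-tori. (2026), arXiv:2601.03209.

\bibitem{12} E. R. Kolchin, Algebraic groups and algebraic dependence. Amer. J. Math. 90 (1968), 1151--1164.

\bibitem{13} C. Lutsko and N. Technau, Full Poissonian local statistics of slowly growing sequences. (2022), arXiv:2206.07809.

\bibitem{14} P. Major, Poisson law for the number of lattice points in a random strip with finite area. Probab. Theory Related Fields 92 (1992), 423--464.

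\bibitem{15} J. Marklof, Pair correlation densities of inhomogeneous quadratic forms. Ann. of Math. (2) 158 (2003), 419--471.

\bibitem{16} F. W. J. Olver, D. W. Lozier, R. F. Boisvert and C. W. Clark, eds., \textit{NIST Handbook of Mathematical Functions}. Cambridge Univ. Press, Cambridge, 2010.

\bibitem{17} J. Pila and A. J. Wilkie, The rational points of a definable set. Duke Math. J. 133 (2006), 591--616.

\bibitem{18} P. Sarnak, Values at integers of binary quadratic forms. In \textit{Harmonic Analysis and Number Theory}, CMS Conf. Proc. 21, Amer. Math. Soc., 1997, 181--203.

\bibitem{19} Ya. G. Sinai, Poisson distribution in a geometric problem. Adv. Soviet Math. 3 (1991), 199--214.

\bibitem{20} J. M. VanderKam, Correlations of eigenvalues on multi-dimensional flat tori. Comm. Math. Phys. 210 (2000), 203--223.

\bibitem{21} G. N. Watson, \textit{A Treatise on the Theory of Bessel Functions}. 2nd edition, Cambridge Univ. Press, Cambridge, 1944.

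\end{thebibliography}
\end{document}
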